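\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\C}{\mathbb C}
\newcommand{\V}{\mathcal V}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title[Linear quantum Hamiltonians under general perturbations]{Linear quantum Hamiltonians under general perturbations: stability in dimension two, instability beyond}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the quantization of a linear flow on the torus $\T^l$, whose spectrum is dense pure point, and we perturb it by a small bounded analytic operator with no special structure. For $l=2$ we prove that, for every such perturbation and almost every frequency, the spectrum remains pure point and the eigenfunctions are smooth. For $l\geq3$ we construct a single, arbitrarily small, analytic perturbation such that for every non-resonant frequency the absolutely continuous spectrum is the whole real line. The structural hypotheses of quantum KAM theory for linear Hamiltonians can therefore be removed, as far as the type of the spectrum is concerned, in dimension two and in no higher dimension.
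\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}\label{intro}

The usual perturbation theory of eigenvalues compares the size of the perturbation with the distance between unperturbed levels. When the levels are dense this comparison is empty, and even the type of the spectrum is in question. The simplest operator of this kind is
\[
L_\omega=-i\hbar\,\omega\cdot\nabla\quad\text{on }L^2(\T^l),\qquad \omega\in\R^l,\quad l\geq2,
\]
with eigenvalues $\hbar\omega\cdot n$, $n\in\Z^l$. It is the quantization of a linear flow. It is also the potential of a constant electric field on the lattice $\Z^l$ and, for $l=2$, the Floquet Hamiltonian of a system with equally spaced levels. The stability of such spectra has been studied by KAM methods since the early eighties; see \cite{Be}.

The difficulty appears after the first step of perturbation theory. The levels become $\hbar\omega\cdot n+a_n$, where the sequence $(a_n)$ is small but otherwise arbitrary. For a single $q\in\Z^l$ the divisors $\hbar\omega\cdot q+a_{n+q}-a_n$ may then be dense in an interval around zero, whatever the arithmetic of $\omega$. The results known to us avoid this in one of three ways.

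The first is to impose a structure which preserves the divisors, as in the work on almost periodic operators \cite{BLS,Cr,Po}. For $L_\omega$, Graffi and Paul \cite{GP} assumed that the symbol of the perturbation has the form
\begin{equation}\label{struct}
\V(\theta,\xi)=\V'(\omega\cdot\xi,\theta),
\end{equation}
and proved that the quantum normal form converges, uniformly in $\hbar$. Paul and Stolovitch \cite{PS} extended this to commuting families and to Brjuno frequencies. They deduced that the spectrum stays pure point, and they pointed out that the hypothesis is restrictive and that only its sufficiency was addressed. The second way is to subtract a counterterm, depending on $\omega$, which restores the unperturbed levels; see \cite{Cr,Po} and, for general analytic perturbations of $L_\omega$, Arnaiz \cite{Ar1,Ar2}. The third, used for Floquet Hamiltonians, is to assume that the gaps grow \cite{Ho,DS}, or that the matrix elements of the perturbation decay or vary slowly at infinity \cite{Co,GT,Ba}.

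\medskip
The goal of the present article is to decide what happens when none of this is assumed. The perturbation is given first, and one asks, as in any KAM theorem, whether the spectrum stays pure point for most frequencies. The answer depends on the dimension.

Let $\hbar>0$, let $\V(\theta,\xi)=\sum_{q\in\Z^l}\widetilde\V(\xi,q)e^{iq\cdot\theta}$ be a function on $\T^l\times\R^l$, let $V$ be its Weyl quantization (see Section \ref{weyl}), and put
\[
H_\omega=L_\omega+V.
\]
We write $\overline\V=\widetilde\V(\cdot,0)$ for the mean of $\V$. For $\rho>0$ we define
\[
\|\V\|_\rho=\sum_q e^{\rho|q|}\sup_{\xi\in\R^l}|\widetilde\V(\xi,q)|,\qquad
\|\V\|^{\C}_\rho=\sum_q e^{\rho|q|}\sup_{|\operatorname{Im}\xi|\leq\rho}|\widetilde\V(\xi,q)|,
\]
the second norm being used for symbols holomorphic in $\xi$.

\bigskip
\centerline{\textbf{Main assumptions}}
\medskip
\begin{itemize}
\item[(H1)] $\V$ is real and $\|\V\|_\rho<\infty$.
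\item[(H2)] $\|\V-\overline\V\|_\rho\leq\ep_0\,\hbar\,|\omega|$.
\end{itemize}
\medskip
No regularity in $\xi$ is required, and the mean $\overline\V$ is an arbitrary bounded function. Our main results are the following (see Theorems \ref{two} and \ref{three} for more general statements).

\begin{theorem}\label{first}
Let $l=2$ and $\rho>0$. There is $\ep_0=\ep_0(\rho)>0$ with the following property. Let $\hbar>0$ and let $\V$ satisfy (H1). Then, for Lebesgue almost every $\omega\in\R^2$ satisfying (H2), $L^2(\T^2)$ has an orthonormal basis of $C^\infty$ eigenfunctions of $H_\omega$.
\end{theorem}

\begin{theorem}\label{second}
Let $l\geq3$ and $\rho,\hbar,\ep>0$. There is a real analytic symbol $\V$ with $\|\V\|^\C_\rho\leq\ep$ such that, for every $\omega\in\R^l$ with rationally independent components, the absolutely continuous spectrum of $H_\omega$ is $\R$.
\end{theorem}

The symbol in Theorem \ref{second} does not depend on $\omega$. Thus for $l\geq3$ no smallness condition, no small divisors condition and no removal of frequencies can replace a structural hypothesis such as \eqref{struct}.

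Let us single out two cases of the positive result.

\begin{coro}[Periodically driven oscillator]\label{floquet}
Let $N$ be the multiplication by $x$ on $\ell^2(\mathbb N)$. Let $V(t)$ be a measurable, $2\pi$-periodic, uniformly bounded family of self-adjoint operators with $|V(t)_{xz}|\leq\ep_0e^{-\rho|x-z|}$ for $x\neq z$. Then, for almost every $\alpha\in\R$, the monodromy operator of $i\partial_tu=(\alpha N+V(t))u$ has pure point spectrum.
\end{coro}

\begin{coro}[Stark localization in an arbitrary potential]\label{stark}
There is an absolute constant $C$ such that, for every bounded $b:\Z^2\to\R$ and almost every field $\omega$ with $|\omega|\geq C$, the operator $\Delta+b(n)+\omega\cdot n$ on $\ell^2(\Z^2)$ has pure point spectrum.
\end{coro}

In Corollary \ref{floquet} the gaps are constant, the perturbation need not decay or settle down at infinity, and it need not be continuous in time.

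\medskip
Let us finish this section with three comments.

First, Theorem \ref{first} concerns the type of the spectrum. Unlike \cite{GP,PS} it gives no convergent normal form, and the threshold in (H2) is proportional to $\hbar$. We do not know whether the threshold can be made uniform in $\hbar$, or removed.

Secondly, the perturbation of Theorem \ref{second} is constructed for a given $\hbar$, and $H_\omega$ also has eigenvalues. The theorem excludes a result valid for all perturbations. It says nothing about generic ones.

Finally, neither proof uses a KAM iteration, and several of our tools are borrowed. The first proof uses fractional moments, as in Aizenman and Molchanov \cite{AM}, and the elimination of double resonances, as in \cite{vDK} and, with the frequency as parameter, in \cite{BG}. The second uses the Chern insulator of \cite{QWZ} and the principle that a Hall current forces absolutely continuous spectrum \cite{FGW,ABJ,BW}. Hall currents in a lattice of frequencies appear in the physics literature \cite{MRH}. To our knowledge the two theorems, the barriers of Proposition \ref{all} and the construction of Section \ref{geometry} are new.

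\section*{Notations}
We put $\T=\R/2\pi\Z$ and identify $L^2(\T^l)$ with $\ell^2(\Z^l)$ through the normalized exponentials $e_n$. The matrix elements of $V$ are $V_{nm}=\langle e_n,Ve_m\rangle$. We denote by $\|\cdot\|_1$ and $\|\cdot\|_{HS}$ the trace and Hilbert--Schmidt norms, and by $\sigma_{ac}$ the absolutely continuous spectrum.

For $l=2$ we write $n=(x,y)$, and $X$, $Y$ are the multiplications by $x$, $y$. The projection on the column $\{x\}\times\Z$ is $P_x$. For an interval $I\subset\Z$ we put $P_I=\sum_{x\in I}P_x$, and $H_I$ is the restriction of $P_IHP_I$ to the range of $P_I$.

\section{Strategy of the proofs}\label{strategy}

A state of energy $E$ lives near the hyperplane $\hbar\omega\cdot n=E$. It can escape to infinity only if $V$ builds a conducting channel along this hyperplane. Far from the origin, different frequencies see different parts of the lattice, so $V$ may try to serve each of them separately. The question is whether there is enough room.

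For $l=2$ the hyperplane is a line, and there is not. After a normalization the operator is $\alpha X+Y+V$. A block of $L$ consecutive columns is exponentially opaque for at least half of the energies, whatever $V$ is (Section \ref{estimates}). For a block at a large distance $a$, changing $\alpha$ by $O(1/a)$ amounts to changing the energy by $O(1)$. Blocks at widely separated distances therefore behave like independent trials. A logarithmic number of trials gives, for almost every $\alpha$, an opaque block at \emph{every} energy. Pure point spectrum follows by excluding resonances between the regions which these blocks separate (Section \ref{pp}).

For $l=3$ there is room for a two-dimensional Chern insulator, decoupled from the rest of the lattice. If the potential $\hbar\omega\cdot n$ is almost constant on a corridor of this insulator, and the corridor goes to infinity while widening, then a Hall current flows and the spectrum has an absolutely continuous part (Section \ref{current}). We build a branching surface which contains such a corridor for every energy and every frequency in an open set (Section \ref{geometry}). At each branching, the position of the corridor reveals one more digit of the frequency, and the next piece of the surface is tilted accordingly. The surface is then placed in the lattice (Section \ref{embed}).

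\begin{remark}[Relevance of the order of the quantifiers]\label{order}
If $V$ may depend on $\omega$, instability is easy in every dimension $l\geq2$. Take $\hbar=1$, and distinct points $n_0,n_1,\dots$ with bounded steps and $|\omega\cdot n_j|\leq\ep$. Put $V_{n_jn_j}=-\omega\cdot n_j$ and $V_{n_jn_{j+1}}=V_{n_{j+1}n_j}=t$, with $t$ small. Then $H_\omega$ contains a free Jacobi matrix. Hence the null set of Theorem \ref{first} must depend on $V$, and cannot be described by an arithmetic condition.
\end{remark}

\section{Weyl quantization and reduction to matrices}\label{weyl}

The Weyl quantization of $\V$ is the operator with matrix elements
\begin{equation}\label{matrix}
V_{nm}=\widetilde\V\big(\hbar(n+m)/2,\,n-m\big);
\end{equation}
see \cite{GP,PS}. Under (H1) it is self-adjoint and $\|V\|\leq\|\V\|_\rho$. We shall prove the two following statements.

\begin{theorem}\label{two}
For every $\rho>0$ there is $\ep=\ep(\rho)>0$ with the following property. Let $V$ be a bounded self-adjoint operator on $\ell^2(\Z^2)$ such that
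\begin{equation}\label{hop}
\|P_xVP_z\|\leq\ep\, e^{-\rho|x-z|}\qquad\text{for }x\neq z.
\end{equation}
Then, for almost every $\alpha\in\R$, the operator $H=\alpha X+Y+V$ has pure point spectrum, and each eigenvector satisfies $\|P_x\psi\|=O(|x|^{-N})$ for all $N$.
\end{theorem}

\begin{theorem}\label{three}
Let $\Phi:[0,\infty)\to(0,\infty)$ be non-increasing. There is a bounded self-adjoint operator $V$ on $\ell^2(\Z^3)$ with $|V_{nm}|\leq\Phi(|n-m|)$ such that $\sigma_{ac}(\omega\cdot n+V)=\R$ whenever $\omega_3\neq0$ and $\omega_1/\omega_3\notin\mathbb Q$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{first} and of the corollaries]
Put $\ep_0=\ep(\rho)/\sqrt2$. By symmetry we may assume that $|\omega_2|\geq|\omega_1|$. Then $H_\omega/\hbar\omega_2=\alpha X+Y+V/\hbar\omega_2$ with $\alpha=\omega_1/\omega_2$, and (H2) gives \eqref{hop} for $V/\hbar\omega_2$. We apply Theorem \ref{two} for each $\omega_2$. The exceptional sets constructed in its proof depend measurably on $\omega_2$, so Fubini's theorem applies.

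An eigenvector satisfies $Y\psi=(E-\alpha X-V/\hbar\omega_2)\psi$, and $V$ is bounded on every polynomially weighted $\ell^2$ space. By induction on $j$ we get $X^NY^j\psi\in\ell^2$ for all $N,j$. So the eigenfunction is smooth.

Corollary \ref{stark} is obtained in the same way. For Corollary \ref{floquet}, extend $V(t)$ by zero to $\ell^2(\Z)$. The Floquet Hamiltonian $-i\partial_t+\alpha N+V(t)$ is then of the form considered in Theorem \ref{two}, with $Y=-i\partial_t$. It has pure point spectrum if and only if the monodromy operator has \cite{Ya}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{second}]
Take $V$ from Theorem \ref{three} with $\Phi(r)=\ep'e^{-(\rho+1)r}$, and extend it by zero from $\Z^3\times\{0\}$ to $\Z^l$. Put $k(\xi)=\prod_j(\sin\pi\xi_j/\pi\xi_j)^2$ and
\[
\widetilde\V(\xi,q)=\sum_{m\in\Z^l}V_{m+q,m}\,k\big(\xi/\hbar-m-q/2\big).
\]
Then \eqref{matrix} holds, and $\V$ is real because $V$ is self-adjoint. The sum $\sum_m|k(\xi/\hbar-m-q/2)|$ is bounded on $|\operatorname{Im}\xi|\leq\rho$, uniformly in $q$. So $\|\V\|_\rho^\C\leq\ep$ if $\ep'$ is small. The subspace $\ell^2(\Z^3\times\{0\})$ reduces $H_\omega$, and Theorem \ref{three} applies to it with the frequency $\hbar(\omega_1,\omega_2,\omega_3)$.
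\end{proof}

\section{Fundamental estimates: the case $l=2$}\label{estimates}

In this section and the next, $H=\alpha X+Y+V$ with $V$ as in \eqref{hop} and $\ep\leq1$, and $\ell=1+\|V\|$. Constants $C$ depend only on $\rho$. The meaning of ``large'' may depend on $V$. For finite $I$ the operator $H_I$ has compact resolvent, and we write $G_I=G_I(E)=(H_I-E)^{-1}$.

\subsection{First estimates}

\begin{lemma}\label{trace}
Let $I\subset\Z$ be an interval, finite or not, let $x\in I$, and let $J\subset\R$ be an interval of length $3\ell$. Then $\tr\big(P_x1_J(H_I)\big)\leq80\,\ell$.
\end{lemma}

\begin{proof}
Let $z=E_0+i\ell$, where $E_0$ is the centre of $J$. We have
\[
(H_I-z)^{-1}P_x=\big(1-(H_I-z)^{-1}V_I\big)(\alpha x+Y-z)^{-1}P_x,
\]
and the first factor has norm at most $2$. Since $|E-z|\leq2\ell$ on $J$,
\[
\|1_J(H_I)P_x\|_{HS}^2\leq16\ell^2\sum_{y\in\Z}|\alpha x+y-z|^{-2}\leq16\ell^2(\ell^{-2}+\pi\ell^{-1})\leq80\,\ell.\qedhere
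\]
\end{proof}

\begin{lemma}\label{frac}
Let $I$ be finite, let $x,z\in I$, and let $J$ be an interval of length $\ell$. Then
\[
\frac1\ell\int_J\|P_xG_I(E)P_z\|^{1/2}\,dE\leq C.
\]
\end{lemma}

\begin{proof}
Let $J'$ be the concentric interval of length $3\ell$. The spectrum outside $J'$ contributes to $G_I(E)$ an operator of norm at most $1$. The rest of $P_xG_I(E)P_z$ is a finite sum $F(E)=\sum_jA_j/(E_j-E)$, where $A_j=|P_x\phi_j\rangle\langle P_z\phi_j|$ and the $\phi_j$ are the eigenvectors with $E_j\in J'$. By Lemma \ref{trace} and the Cauchy--Schwarz inequality, $\sum\|A_j\|_{HS}\leq80\ell$.

For numbers $a_j\geq0$, Boole's identity says that $\{E:|\sum a_j/(E_j-E)|>\lambda\}$ has measure $2\sum a_j/\lambda$. Splitting complex numbers into four such parts, we get
\[
\int_J\Big|\sum_j\frac{a_j}{E_j-E}\Big|^{1/2}dE\leq C\Big(\ell\sum_j|a_j|\Big)^{1/2},\qquad a_j\in\C.
\]
Apply this to $a_j=\langle g,A_j\rangle_{HS}$, where $g$ is a standard complex Gaussian vector in the span of the $A_j$, and take expectations. Since $\mathbb E|\langle g,A\rangle|^p=c_p\|A\|_{HS}^p$, Jensen's inequality gives $\int_J\|F\|_{HS}^{1/2}\leq C\ell$.
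\end{proof}

\subsection{Opaque blocks}

Let $I=(a,a+L]$ be a block of $L$ columns. For $a\leq u<a+L$ put $I_u=(u,a+L]$ and
\[
g_u=\sum_{z\in I_u}e^{-\rho(z-u-1)}\,\|P_{u+1}G_{I_u}P_z\|.
\]

\begin{definition}
Let $\kappa\in\{1,2\}$. The block $I$ is \emph{$\kappa$-good} at $(\alpha,E)$ if
\[
\max_u\|G_{I_u}\|\leq\kappa L^3\qquad\text{and}\qquad\sum_u(\ep g_u)^{1/2}\leq\kappa\rho L/20.
\]
\end{definition}

\begin{proposition}\label{good}
If $\ep=\ep(\rho)$ is small enough and $L$ is large, the following holds for every block $I$ of length $L$.
\begin{enumerate}
\item For every $\alpha$ and every interval $J$ of length $\ell$, the block is $1$-good for at least half of the energies $E\in J$.
\item If $I$ is $1$-good at $(\alpha,E)$ and $|(\alpha'-\alpha)x-(E'-E)|\leq L^{-7}$ for all $x\in I$, then $I$ is $2$-good at $(\alpha',E')$.
\item If $I$ is $2$-good, then
\begin{equation}\label{opaque}
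\|P_xG_IP_z\|\leq CL^3e^{\rho L/10-\rho|x-z|}\qquad\text{for all }x,z\in I.
\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
(1) By Lemma \ref{frac} the mean of $g_u^{1/2}$ over $J$ is at most $C$. By Markov's inequality the second condition fails on a fraction at most $C\sqrt\ep$ of $J$. We fix $\ep$ so that this is at most $1/4$. The first condition fails only within $L^{-3}$ of an eigenvalue of one of the $L$ operators $H_{I_u}$. By Lemma \ref{trace} each of them has at most $80\ell L$ eigenvalues near $J$. So this happens on a fraction at most $160/L$.

(2) By the resolvent identity each $G_{I_u}$ changes by at most $2/L$ in norm. So each $g_u$ changes by at most $C/L$, and $\sum(\ep g_u)^{1/2}$ changes by at most $C\sqrt L$.

(3) By self-adjointness we may assume $x\geq z$. Let $\psi=G_IP_z\phi$ with $\|\phi\|=1$, and put
\[
S_u=\sum_{x'\in I,\ x'\leq u}e^{-\rho(u-x')}\|P_{x'}\psi\|.
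\]
Then $S_z\leq CL^3$. For $u\geq z$ the vector $(H_I-E)\psi$ vanishes on $I_u$, so that
\[
P_{I_u}\psi=-G_{I_u}P_{I_u}V(P_I-P_{I_u})\psi.
\]
By \eqref{hop} this gives $\|P_{u+1}\psi\|\leq\ep e^{-\rho}g_uS_u$. Therefore
\[
S_{u+1}=e^{-\rho}S_u+\|P_{u+1}\psi\|\leq e^{-\rho}(1+\ep g_u)S_u.
\]
Since $\log(1+t)\leq\sqrt t$, we have $\prod_u(1+\ep g_u)\leq e^{\rho L/10}$. As $\|P_x\psi\|\leq S_x$, \eqref{opaque} follows.
\end{proof}

\section{Proof of the stability theorem}\label{pp}

It is enough to prove Theorem \ref{two} for $|\alpha|\leq A$, with $A$ fixed. For an integer $\nu\geq1$ we put
\[
R_\nu=2^{100\nu^2+1},\qquad\delta_\nu=e^{-\rho2^\nu/10}.
\]

\subsection{Barriers at all energies}

\begin{proposition}\label{all}
For almost every $\alpha$ the following holds for all large $\nu$. For every $E\in[-2^\nu,2^\nu]$, each of the intervals $[2^{10\nu},R_\nu]$ and $[-R_\nu,-2^{10\nu}]$ contains a block of length $L=2^\nu$ which satisfies \eqref{opaque}.
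\end{proposition}

\begin{proof}
By the reflection $(x,\alpha)\mapsto(-x,-\alpha)$ it suffices to treat the first interval. Put $a_k=L^{10k}$, and consider the blocks $I^k=(a_k,a_k+L]$ for $1\leq k\leq10\nu$. They lie in $[2^{10\nu},R_\nu]$. Let $\mathcal P_k$ be the partition of $\R$ into the intervals $[j\ell/a_k,(j+1)\ell/a_k)$, $j\in\Z$. These partitions are nested.

Fix $E_0$. Let $B\in\mathcal P_k$ have left endpoint $\alpha_B$, and for $\alpha\in B$ put $E^*(\alpha)=E_0-(\alpha-\alpha_B)a_k$. As $\alpha$ runs over $B$, $E^*(\alpha)$ runs over an interval of length $\ell$. By Proposition \ref{good}(1), at least half of the intervals $B'\in\mathcal P_{k+1}$ contained in $B$ contain a point $\alpha$ such that $I^k$ is $1$-good at $(\alpha_B,E^*(\alpha))$.

Let $B'$ and $\alpha$ be such. For $\alpha'\in B'$, $|E-E_0|\leq L^{-8}$ and $x\in I^k$ we have
\[
(\alpha'-\alpha_B)x-(E-E^*(\alpha))=(\alpha'-\alpha)x+(\alpha-\alpha_B)(x-a_k)-(E-E_0).
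\]
The modulus of this is at most $2\ell L^{-10}+\ell L^{-9}+L^{-8}\leq L^{-7}$. By Proposition \ref{good}(2), $I^k$ is $2$-good at $(\alpha',E)$ for all $\alpha'\in B'$ and all $|E-E_0|\leq L^{-8}$. Let us then say that $B'$ succeeds.

At each of the $10\nu$ steps, at least half of the subintervals of each interval succeed. So the set of $\alpha\in[-A,A]$ which lie in no successful interval has measure at most $(2A+2\ell)2^{-10\nu}$. We take the union over the $2L^9+1$ points $E_0\in L^{-8}\Z\cap[-L,L]$, and get a set of measure $O(2^{-\nu})$. The Borel--Cantelli lemma and Proposition \ref{good}(3) conclude.
\end{proof}

\subsection{Absence of double resonances}

\begin{proposition}\label{double}
For almost every $\alpha$ the following holds for all large $\nu$. If $\Lambda\subset[-R_\nu,R_\nu]$ and $\Lambda'\subset\pm[2R_\nu,R_{\nu^5}]$ are intervals, then
\[
\dist\big(\sigma(H_\Lambda)\cap[-2^\nu,2^\nu],\ \sigma(H_{\Lambda'})\big)\geq\delta_\nu.
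\]
\end{proposition}

\begin{proof}
Put $R=R_{\nu^5}$. The eigenvalues of $H_\Lambda$ are given by analytic functions of $\alpha\in\R$ \cite[Theorem VII.3.9]{Ka}. Their derivatives are expectations of $X$, so they lie in $[\min\Lambda,\max\Lambda]$. The same is true for $\Lambda'$. Hence the difference of an eigenvalue of $H_\Lambda$ and one of $H_{\Lambda'}$ is monotone, with slope at least $1$ in modulus. It is smaller than $\delta_\nu$ in modulus on a set of measure at most $2\delta_\nu$.

A branch which meets $[-2^\nu-1,2^\nu+1]$ for some $|\alpha|\leq A$ has modulus at most $(A+2)R$ at $\alpha=0$. By Lemma \ref{trace} each operator has $O(R^2)$ such branches. There are $O(R^4)$ pairs of intervals. So the exceptional set has measure $O(R^8\delta_\nu)$, which is summable because $\log R=O(\nu^{10})$.
\end{proof}

\subsection{Proof of Theorem \ref{two}}

Fix $\alpha$ as in Propositions \ref{all} and \ref{double}. Let $\psi\neq0$ be a solution of $H\psi=E\psi$ with $\|P_x\psi\|=O(1+|x|)$. We show that it decays.

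Let $I$ be one of the two blocks given by Proposition \ref{all} for $E$ and $\nu$, with $L=2^\nu$, and let $m_\nu^\pm$ be the midpoints of these blocks. We have $P_I\psi=-G_IP_IV(1-P_I)\psi$. For $x$ in the middle third of $I$, \eqref{hop} and \eqref{opaque} give
\[
\|P_x\psi\|=O\big(L^4R_\nu\,e^{\rho L/10-\rho L/3}\big)\leq e^{-\rho L/5}
\]
when $\nu$ is large. Now let $\Lambda$ be an interval whose endpoints are two such midpoints, both of order at least $\nu$. Then
\begin{equation}\label{quasi}
\|(H_\Lambda-E)P_\Lambda\psi\|\leq C\sum_{z\notin\Lambda}e^{-\rho\dist(z,\Lambda)}\|P_z\psi\|\leq e^{-\rho2^\nu/7}.
\end{equation}
Indeed, an endpoint of order $\mu$ contributes $O(e^{-\rho2^\mu/5}+R_\mu e^{-\rho2^\mu/6})$ to the sum.

Apply \eqref{quasi} first to $\Lambda=[m^-_\nu,m^+_\nu]$. As $\|P_\Lambda\psi\|$ stays away from zero, $H_\Lambda$ has an eigenvalue within $\delta_\nu/2$ of $E$ for large $\nu$. Consider next
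\[
\Lambda'=[m^+_{11\nu^2},m^+_{\nu^5}]\subset[2R_\nu,R_{\nu^5}].
\]
By Proposition \ref{double}, $\|G_{\Lambda'}(E)\|\leq2/\delta_\nu$. So \eqref{quasi}, applied to $\Lambda'$, gives
\[
\|P_{\Lambda'}\psi\|\leq2\delta_\nu^{-1}\exp\big(-\rho\,2^{11\nu^2}/7\big)\leq e^{-2^\nu}.
\]
For large $\nu$ the interval $\Lambda'$ contains $[R_{11\nu^2},R_{11(\nu+1)^2}]$. These intervals cover a half-line, and $\log x=O(\nu^4)$ on them. Hence $\|P_x\psi\|=O(x^{-N})$ for all $N$ as $x\to+\infty$. The same argument applies as $x\to-\infty$.

It remains to use the standard expansion in generalized eigenvectors. Fix $n_0$. Let $\mu_{nm}$ be the spectral measures of $H$, put $\mu=\mu_{n_0n_0}$, and let $\psi_E(n)=\frac{d\mu_{nn_0}}{d\mu}(E)$. For a bounded interval $J$ we have $\int_J|\psi_E(n)|^2d\mu\leq\mu_{nn}(J)$. So Lemma \ref{trace}, with $I=\Z$, gives
\[
\int_J\sum_x(1+|x|)^{-2}\|P_x\psi_E\|^2\,d\mu(E)<\infty.
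\]
Thus for $\mu$-almost every $E$ we have $\|P_x\psi_E\|=O(1+|x|)$, together with $\psi_E(n_0)=1$ and $H\psi_E=E\psi_E$. By what precedes $\psi_E\in\ell^2$, so $E$ is an eigenvalue. Since the eigenvalues are countable, $\mu$ is atomic. The theorem is proved.\qed

\section{Fundamental estimates: currents on a sheet}\label{current}

We turn to Theorem \ref{three}. From now on
\[
s_j=10^{4j},\qquad b=\frac{\log(5/4)}{\log10^4},\qquad w(s)=s^{b/4}.
\]

\subsection{Sheets and corridors}

We consider finite words $v=(v_1,\dots,v_j)$ in the letters $\pm1$. The length of $v$ is $|v|$, and $v|k$ is its prefix of length $k$.

\begin{definition}
Let $\mathcal W$ be a set of words of a given length $j_0$. The \emph{sheet} $\Sigma$ is the set of triples $(v,s,h)$, where $v|j_0\in\mathcal W$ and $s,h$ are integers with
\[
s_{|v|}\leq s<s_{|v|+1},\qquad|h|\leq s.
\]
We put $T(v,s,h)=(v,s,h+1)$ if $h<s$. We put $S(v,s,h)=(v',s+1,h)$, where $v'=v$ unless $s+1=s_{|v|+1}$. In that case $v'$ is $v$ followed by $+1$ if $h\geq0$, and by $-1$ if $h<0$. The pairs $\{p,Sp\}$ and $\{p,Tp\}$ are the \emph{edges} of $\Sigma$.
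\end{definition}

So at each time $s_j$ every piece of the sheet is slit at $h=0$, and each half is continued by a new piece. We also write $S,T$ for the corresponding partial isometries of $\ell^2(\Sigma)$. On $\ell^2(\Sigma)\otimes\C^2$ we define
\begin{equation}\label{chern}
K=\begin{pmatrix}B&A^*\\A&-B\end{pmatrix},\qquad B=\frac{T-T^*}{2i},\qquad A=1-\frac{T+T^*}2-S.
\end{equation}
Then $K$ is self-adjoint and $\|K\|\leq4$. Its matrix elements are bounded by $1$ and vanish on the diagonal. The same formula defines $K$ on the plane $\Z^2$ and on the half-plane $\{s\geq0\}$.

\begin{definition}
A \emph{corridor} is a pair $(\sigma,f)$. Here $\sigma$ is an infinite word with $\sigma|j_0\in\mathcal W$, and $f$ is a locally Lipschitz real function such that $f'(s)\to0$ as $s\to\infty$ and
\begin{equation}\label{slit}
\sigma_kf(s_k)\geq3w(s_k)\qquad\text{for all large }k.
\end{equation}
The \emph{box} $Q(s)$ is the set of points $(v,s',h)\in\Sigma$ such that $v$ is a prefix of $\sigma$, $|s'-s|\leq w(s)$ and $|h-f(s)|\leq w(s)$.
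\end{definition}

By \eqref{slit} the boxes avoid the slits. So for large $s$ the box $Q(s)$ is a copy of a rectangle of $\Z^2$, and each of its interior points has its four usual neighbours.

\begin{proposition}\label{hall}
Let $U$ be a real diagonal matrix on $\ell^2(\Sigma)\otimes\C^2$, not necessarily bounded. Suppose that there is a corridor such that $|U|\leq1/2$ on $Q(s)$ for all large $s$. Then $0\in\sigma_{ac}(K+U)$.
\end{proposition}

\subsection{Three lemmas}

Let $\varphi\in C_c^\infty(-\frac12,\frac12)$ be real and not identically zero.

\begin{lemma}\label{local}
Let $H=K+U$ on a part of a sheet or of the plane, and let $\delta_p$ be a basis vector at the point $p$. Let $H^r$ be the restriction of $H$ to the ball of radius $r$ around $p$ for the graph distance. Then
\[
\|\varphi(H)\delta_p-\varphi(H^r)\delta_p\|\leq C_N(1+r)^{-N}\qquad\text{for all }N,
\]
with $C_N$ independent of $U$. If this ball is a ball of $\Z^2$ on which $|U|\leq1/2$, then $\|\varphi(H)\delta_p\|\leq2C_N(1+r)^{-N}$.
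\end{lemma}

\begin{proof}
Expand $e^{i\tau H}\delta_p$ and $e^{i\tau H^r}\delta_p$ in Dyson series in powers of $K$. The terms of order at most $r$ coincide. So the difference has norm at most $2\sum_{k>r}(4|\tau|)^k/k!$, which is $O(2^{-r})$ for $|\tau|\leq r/30$. Integrating against $\widehat\varphi$ gives the first claim.

On the plane, replace $T$ by $e^{ik}$ and $S$ by $e^{ik'}$. Then $K^2=\sin^2k+|1-\cos k-e^{ik'}|^2\geq1$. Hence $\varphi(K+U')=0$ on the plane whenever $|U'|\leq1/2$. The second claim follows by applying the first to both operators.
\end{proof}

\begin{lemma}\label{edge}
On the half-plane $\{s\geq0\}$, let $\Pi$ be the projection on $\{h\geq0\}$. Then
\[
\tr\big(\varphi(K)\,i[K,\Pi]\,\varphi(K)\big)=\frac1{2\pi}\int\varphi^2.
\]
\end{lemma}

\begin{proof}
The operator is trace class by Lemma \ref{local}. Replace $T$ by $e^{ik}$. Then $B=\sin k$ and $A=m-S$, where $m=1-\cos k$ and $S$ is the unilateral shift. We have
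\[
K(k)^2=\sin^2k+\operatorname{diag}(A^*A,AA^*),\qquad A^*A\geq(1-m)^2=\cos^2k.
\]
The operator $AA^*$ has the same non-zero spectrum as $A^*A$. Its kernel is spanned by $(m^s)_{s\geq0}$ if $m<1$, and is trivial otherwise. So the spectrum of $K(k)$ in $(-1,1)$ is empty for $\pi/2\leq|k|\leq\pi$, and consists of the simple eigenvalue $\lambda(k)=-\sin k$ for $|k|<\pi/2$.

The commutator $[T,\Pi]$ is minus the shift from the row $h=-1$ to the row $h=0$. Hence the trace equals
\[
-\frac1{2\pi}\int_{-\pi}^{\pi}\tr\big(\varphi(K(k))^2K'(k)\big)dk=-\frac1{2\pi}\int_{-\pi/2}^{\pi/2}\varphi(\lambda(k))^2\lambda'(k)\,dk=\frac1{2\pi}\int\varphi^2.\qedhere
\]
\end{proof}

The next lemma is classical, in the line of \cite{HH}. We include a proof.

\begin{lemma}\label{sing}
Let $H$ be self-adjoint, and let $\Pi$ be an orthogonal projection which preserves its domain. Suppose that $J=\varphi(H)\,i[H,\Pi]\,\varphi(H)$ is trace class and that $\sigma_{ac}(H)\cap\operatorname{supp}\varphi=\emptyset$. Then $\tr J=0$.
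\end{lemma}

\begin{proof}
Let $\eta>0$. The finite measure $\mu(\Omega)=\tr(1_\Omega(H)|J|)$ is singular, so there is a compact null set whose complement has $\mu$-measure at most $\eta$. Let $E_m$ be the spectral projection of $H$ on $[m/M,(m+1)/M)$. The intervals which do not meet the compact set contribute at most $\eta$ to $\tr J=\sum_m\tr(E_mJE_m)$. The others are $o(M)$ in number as $M\to\infty$.

We have $E_mJE_m=i[H-m/M,\,E_m\varphi(H)\Pi\varphi(H)E_m]$, which has norm $O(1/M)$. Write $J=J'+J''$, with $J'$ of finite rank $N$ and $\|J''\|_1\leq\eta$. Splitting the trace along the range of $E_mJ'E_m$ and its orthogonal complement, we get
\[
|\tr(E_mJE_m)|\leq N\,O(1/M)+\|E_mJ''E_m\|_1.
\]
Since $\sum_m\|E_mJ''E_m\|_1\leq\eta$, we obtain $|\tr J|\leq2\eta+o(1)$.
\end{proof}

\subsection{Proof of Proposition \ref{hall}}

Let $r$ be a large integer. Choose $s_*$ so large that $w(s_*)\geq4r$ and $|f(s)-f(s_*)|\leq1$ on $[s_*,s_*+r]$. Put $h_*(s)=\lfloor f(s_*)\rfloor$ on this interval, and $h_*(s)=\lfloor f(s)\rfloor$ afterwards.

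Let $H$ be obtained from $K+U$ by two operations. We restrict it to $\{s\geq s_*\}$. We then replace $U$ by $0$ at the points of the corridor with $s\leq s_*+r$ and $|h-h_*(s_*)|\leq r$. Only finitely many points are concerned, so $\sigma_{ac}(H)=\sigma_{ac}(K+U)$ by the Kato--Rosenblum theorem \cite[Theorem X.4.4]{Ka}.

We split $\{s\geq s_*\}$ into an upper and a lower part. If $v$ is a prefix of $\sigma$, the point $(v,s,h)$ is upper when $h\geq h_*(s)$. Otherwise, let $k$ be the first index with $v_k\neq\sigma_k$; the point is upper when $v_k=+1$. Let $\Pi$ be the projection on the upper part.

An edge which leaves the prefixes of $\sigma$ at time $s_k$ does not change side. Indeed, by \eqref{slit}, $h_*(s_k-1)$ has the sign of $\sigma_k$, while this edge lies in the opposite half. So the edges which join the two parts all lie within a bounded distance of the curve $h=f(s)$, on the prefixes of $\sigma$. There are a bounded number of them for each $s$.

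Accordingly $i[H,\Pi]=\sum_eJ_e$, where $e$ runs over these edges and $J_e$ is a bounded matrix supported on the endpoints of $e$. Let $p$ be such an endpoint, at time $s$. The ball around $p$ of radius $\min(s-s_*,w(s)/2)-O(1)$ is a ball of $\Z^2$ on which $|U|\leq1/2$. Since $w(s)\geq(1+s-s_*)^{b/4}$, Lemma \ref{local} gives
\[
\|\varphi(H)J_e\varphi(H)\|_1\leq C(1+s-s_*)^{-2},
\]
uniformly in $r$. So $J=\varphi(H)\,i[H,\Pi]\,\varphi(H)$ is trace class.

Now fix $s-s_*$ and let $r\to\infty$. On the ball of radius $r/2$ around $p$, the operators $H$ and $\Pi$ coincide with those of Lemma \ref{edge}. By Lemma \ref{local}, $\tr(\varphi(H)J_e\varphi(H))$ tends to the corresponding term for the half-plane. By dominated convergence $\tr J\to\frac1{2\pi}\int\varphi^2\neq0$.

By Lemma \ref{sing}, $\sigma_{ac}(K+U)$ meets the support of $\varphi$. This support is arbitrarily close to $0$, and $\sigma_{ac}$ is closed.\qed

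\section{Construction of the sheet}\label{geometry}

We now place a sheet in $\R^3=\R^2\times\R$, so that it has a corridor along every plane of moderate slope.

\begin{proposition}\label{sheet}
There is an absolute integer $C_0$ with the following property. For every open interval $\Theta\subset(0,1)$ there are a sheet $\Sigma$ and maps $\gamma:\Sigma\to\R^2$, $\zeta:\Sigma\to\R$ such that:
\begin{enumerate}
\item the $2$-neighbourhood of $\gamma(\Sigma)$ lies in the sector $\{x>0,\ y/x\in\Theta\}$;
\item $|\gamma(p)-\gamma(p')|+|\zeta(p)-\zeta(p')|\leq C_0$ for every edge $\{p,p'\}$;
\item every unit cube with sides parallel to the axes contains $(\gamma(p),\zeta(p))$ for at most $C_0$ points $p$;
\item for every $\beta\in\R^2$ with $|\beta|\leq1$ and every $e\in\R$, there is a corridor such that
\[
\sup_{Q(s)}|\beta\cdot\gamma+\zeta-e|\to0\qquad\text{as }s\to\infty.
\]
\end{enumerate}
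\end{proposition}

\subsection{Definition of the maps}

Choose $m_*$ and $\vartheta>0$ with $[m_*-3\vartheta,m_*+3\vartheta]\subset\Theta$. Put
\[
d_k=(1,\,m_*+(-1)^k\vartheta),\qquad\eta_k=2(4/5)^k=2s_k^{-b},\qquad W(s)=s^{b/2}.
\]
To each word $v$ we attach a guess $\beta_v\in\R^2$ for the slope $\beta$. We put $\beta_\emptyset=0$. If $|v|=k$ and $v'$ is $v$ followed by the letter $\iota$, we define $\beta_{v'}$ by
\begin{equation}\label{guess}
(\beta_{v'}-\beta_v)\cdot d_k=-\iota\,\eta_k/2,\qquad(\beta_{v'}-\beta_v)\cdot d_{k+1}=0.
\end{equation}
Thus $|\beta_{v'}-\beta_v|\leq C\eta_k/\vartheta$.

We also attach to $v$ a polygonal line $g_v:[1,s_{|v|+1}]\to\R^2$, defined by $g_v(1)=(1,m_*)$ and
\[
g_v'=d_k+\Big(0,\ \vartheta\sum_{i=1}^kv_i100^{-i}\Big)\qquad\text{on }(s_k,s_{k+1}).
\]
Its first coordinate is $s$. Finally we need the folding function
\[
z(s,h)=W(s)\,\dist\big(h/W(s),\,2\Z\big)\in[0,W(s)].
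\]

Let $j_0$ be large, depending on $\vartheta$, and let $\mathcal W$ be the set of words of length $j_0$ with $|\beta_v|\leq2$. On the corresponding sheet we have $|\beta_v|\leq3$. Writing $k(r)=k$ for $s_k\leq r<s_{k+1}$, we define
\begin{align*}
\gamma(v,s,h)&=g_v(s)+(0,z(s,h)),\\
\zeta(v,s,h)&=\frac h{W(s)}-\int_1^s\beta_{v|k(r)}\cdot g_v'(r)\,dr-\beta_v\cdot(0,z(s,h)).
\end{align*}

\subsection{Proof of (1), (2) and (3)}

The slope of $g_v$ stays in $[m_*-2\vartheta,m_*+2\vartheta]$, and $W(s)=o(s)$. This gives (1) for large $j_0$.

For $|h|\leq s$, the partial derivatives of $z$ and of $h/W(s)$ are bounded by absolute constants. So are $g_v'$ and $\beta_v$. At a branching, the change of $\beta_v$ adds to $\zeta$ a jump of at most $C\eta_kW(s_{k+1})/\vartheta$. This is less than $1$ for large $j_0$. This gives (2).

Consider a unit cube. It determines $s$ up to two values; fix one of them. Suppose that two words $v,v'$ of length $j=k(s)$ first differ at an index $i<j$. From time $s_i\leq s/2$ on, the slopes of $g_v$ and $g_{v'}$ differ by at least $\vartheta100^{-i}$, with a constant sign. Since $100^i\leq s^{1/2}$,
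\[
|g_v(s)-g_{v'}(s)|\geq\vartheta s^{1/2}/2>W(s)+1.
\]
So at most two words occur in the cube.

Fix $v$ as well. The cube confines $z(s,h)$ to an interval of length $1$. By the formula for $\zeta$, it then confines $h/W(s)$ to an interval of length $4$. When $h/W(s)$ stays between two consecutive integers, $z$ is affine in $h$ with slope $\pm1$. So at most ten values of $h$ occur, and (3) follows.

\subsection{Proof of (4)}

Fix $\beta$ and $e$. For an infinite word $\sigma$, write $\beta_k=\beta_{\sigma|k}$ and let $g$ be the corresponding polygonal line. On the prefixes of $\sigma$ we have
\begin{equation}\label{potential}
\beta\cdot\gamma+\zeta=\frac h{W(s)}+D(s)+(\beta-\beta_{k(s)})\cdot(0,z(s,h)),
\end{equation}
where
\[
D(s)=\beta\cdot g(1)+\int_1^s(\beta-\beta_{k(r)})\cdot g'(r)\,dr.
\]
Note that $D$ on $[1,s_{k+1}]$ depends only on $\sigma|k$. Put $p_k=(\beta-\beta_k)\cdot d_k$ and $q_k=(\beta-\beta_k)\cdot d_{k+1}$. We shall choose the letters one after the other so that
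\begin{equation}\label{invariant}
|p_k|\leq\eta_k,\qquad|q_k|\leq\eta_{k+1}.
\end{equation}
This holds for $k=0$. Since $d_{k+2}=d_k$, \eqref{guess} gives $p_{k+1}=q_k$ and $q_{k+1}=p_k+\sigma_{k+1}\eta_k/2$. As $\eta_{k+2}=0.64\,\eta_k$, we see that \eqref{invariant} passes from $k$ to $k+1$ provided that
\begin{equation}\label{rule}
\sigma_{k+1}p_k\leq\eta_k/10.
\end{equation}

Choose $k_0$ such that $|e|+2\leq\eta_ks_k$ for $k\geq k_0$. For $k<k_0$ we take $\sigma_{k+1}$ with $\sigma_{k+1}p_k\leq0$. For $k\geq k_0$ we take it such that
\begin{equation}\label{side}
\sigma_{k+1}\big(e-D(s_{k+1})\big)\geq0.
\end{equation}
Let us check \eqref{rule} in the second case, assuming \eqref{invariant} up to $k$. The second component of $\beta-\beta_k$ has modulus $|p_k-q_k|/2\vartheta\leq\eta_k/\vartheta$. So on $(s_k,s_{k+1})$ the derivative $D'$ is constant, and
\[
|D'-p_k|\leq\eta_k/99,\qquad|D'|\leq2\eta_k.
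\]
The same bounds hold at the earlier stages. Therefore
\[
|e-D(s_k)|\leq|e|+2+\sum_{i<k}2\eta_is_{i+1}\leq4\eta_ks_k.
\]
By \eqref{side} we get $\sigma_{k+1}D'\cdot(s_{k+1}-s_k)\leq4\eta_ks_k$. Hence $\sigma_{k+1}p_k\leq4\eta_k/9999+\eta_k/99$, which implies \eqref{rule}.

So \eqref{invariant} holds for all $k$, and $|\beta-\beta_k|\leq C\eta_k/\vartheta$. In particular $\sigma|j_0\in\mathcal W$ if $j_0$ is large, and this condition on $j_0$ does not depend on $\beta$ or $e$. We also get $D'(s)=O(s^{-b})$ and $D(s)=O(s^{1-b})$.

Let $\tilde\sigma(s)$ be the piecewise linear function with $\tilde\sigma(s_k)=\sigma_k$, and put
\[
f(s)=W(s)\big(e-D(s)\big)+3w(s)\tilde\sigma(s).
\]
Then $f'(s)=O(s^{-b/2})$, and \eqref{side} gives \eqref{slit}. So $(\sigma,f)$ is a corridor. On $Q(s)$, the sum of the first two terms of \eqref{potential} is $e+O(w/W)=e+O(s^{-b/4})$. The last term is $O(s^{-b}W)=O(s^{-b/2})$. Proposition \ref{sheet} is proved.\qed

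\section{The case $l\geq3$}\label{embed}

We prove Theorem \ref{three}. Let $\mathcal N$ be the set of $\omega\in\R^3$ with $\omega_3\neq0$ and $\omega_1/\omega_3\notin\mathbb Q$. We write $\omega=\omega_3(\alpha,1)$ with $\alpha\in\R^2$, and $n=(n',n_3)$ with $n'\in\Z^2$.

\begin{lemma}\label{patch}
Every $\omega^0\in\mathcal N$ has an open neighbourhood $O$ with the following property. For every open interval $\Theta\subset(0,1)$ there are a set $Z\subset\{n\in\Z^3:n_1>0,\ n_2/n_1\in\Theta\}$ and a self-adjoint operator $V$ on $\ell^2(Z)$ such that $|V_{nm}|\leq\Phi(|n-m|)$, $\|V\|\leq5\Phi(0)$, and
\[
\sigma_{ac}(\omega\cdot n+V)=\R\qquad\text{for all }\omega\in O.
\]
\end{lemma}

\begin{proof}
\emph{Choice of the constants.} Write $\omega^0=\omega_3^0(\alpha^0,1)$, and choose an integer $M\geq|\omega^0_3|/\Phi(0)$. Since $\alpha_1^0$ is irrational, there is an integer $R\geq2C_0$ such that any $R$ consecutive multiples of $\alpha_1^0$ meet every interval of length $1/M$ modulo $1$.

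Partition $\R^2\times\R$ into cells, which are the products of a unit square of the integer grid by an interval $[j/M,(j+1)/M)$. Give to $n\in\Z^3$ the coordinates
\[
\big(n'/R,\ \alpha^0\cdot n'+n_3\big).
\]
By the choice of $R$, each cell contains at least $R\geq2C_0$ lattice points: one for each value of $n_2$.

\emph{Embedding.} Take $\Sigma,\gamma,\zeta$ from Proposition \ref{sheet}. By (3) there is an injection $(p,\iota)\mapsto n(p,\iota)$ of $\Sigma\times\{1,2\}$ into $\Z^3$ such that $n(p,\iota)$ lies in the cell of $(\gamma(p),\zeta(p))$. Let $Z$ be its image. By (1), $Z$ lies in the required sector.

The point of $\R^3$ whose coordinates are $(\gamma(p),\zeta(p))$ is
\[
c(p)=\big(R\gamma(p),\ \zeta(p)-R\,\alpha^0\cdot\gamma(p)\big).
\]
By (2) there is $R'$, depending only on $R$, $\alpha^0$ and $C_0$, such that $|n(p,\iota)-c(p)|\leq R'$, and $|n(p,\iota)-n(p',\iota')|\leq R'$ whenever $p=p'$ or $\{p,p'\}$ is an edge. Moreover
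\[
|\omega^0\cdot(n(p,\iota)-c(p))|\leq|\omega_3^0|/M\leq\Phi(0).
\]
Put $t=\Phi(R')$. Identify $\ell^2(Z)$ with $\ell^2(\Sigma)\otimes\C^2$, and define
\[
V=tK-\operatorname{diag}\big(\omega^0\cdot(n(p,\iota)-c(p))\big).
\]
This operator satisfies the required bounds.

\emph{Spectrum.} Let $O$ be the set of $\omega$ such that
\[
\omega_3\neq0,\qquad R|\alpha-\alpha^0|<1,\qquad R'|\omega-\omega^0|<t/4.
\]
It does not depend on $\Theta$. For $\omega\in O$ and $E\in\R$ put $\beta=R(\alpha-\alpha^0)$ and $e=E/\omega_3$. Then $\omega\cdot n+V-E=t(K+U)$, where $U$ is diagonal and
\[
tU(p,\iota)=\omega_3\big(\beta\cdot\gamma(p)+\zeta(p)-e\big)+(\omega-\omega^0)\cdot\big(n(p,\iota)-c(p)\big).
\]
The second term is at most $t/4$ in modulus. By (4) the first tends to zero along a corridor. So Proposition \ref{hall} applies, and $E\in\sigma_{ac}(\omega\cdot n+V)$.
\end{proof}

By Lindel\"of's theorem, countably many of these neighbourhoods $O_1,O_2,\dots$ cover $\mathcal N$. Choose pairwise disjoint intervals $\Theta_i\subset(0,1)$, and let $Z_i$, $V_i$ be given by Lemma \ref{patch} for $O_i$ and $\Theta_i$. The sets $Z_i$ are disjoint. Let $V$ be the direct sum of the $V_i$, extended by zero. Each $\ell^2(Z_i)$ reduces $\omega\cdot n+V$, so the absolutely continuous spectrum is $\R$ for all $\omega\in\bigcup O_i$. This proves Theorem \ref{three}.\qed

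\begin{remark}
The proof gives the conclusion on an open set of frequencies of full measure. For $\omega\in O_i$ it also survives the addition of any real diagonal potential bounded by $t_i/8$, where $t_i$ is the constant $t$ of Lemma \ref{patch} for $O_i$. In particular a weak random potential does not restore localization.
\end{remark}

\end{document}
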